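\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\title{The spectral gap of the PASEP with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 82C22, 60J27}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PPP}{\mathbf{P}}

\begin{document}

\begin{abstract}
In the partially asymmetric exclusion process (PASEP), particles on $N$ sites
jump right at rate $1$ and left at rate $q<1$, and are exchanged with a
reservoir at each end. The steady state is known in great detail. The rate at
which it is approached, the spectral gap, was predicted by de Gier and Essler
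from the Bethe ansatz. They found that the gap has phase transitions which the
steady state does not have.

We determine the limit of the gap as $N\to\infty$ for all $0\le q<1$ and general
boundary rates, and so prove that these transitions occur. In the low and high
density phases the limit is given by four explicit formulas, and it is a lower
bound on the gap for every $N$. On the coexistence line we prove that the gap
is asymptotic to an explicit multiple of $N^{-2}$. The proofs use couplings and
time reversal, and do not use the Bethe ansatz.
\end{abstract}

\maketitle

\section{Introduction}

The partially asymmetric exclusion process (PASEP) is a standard example of a
system kept out of equilibrium by its boundaries. Particles occupy the sites
$1,\dots,N$, at most one to a site, and jump right at rate $1$ and left at rate
$q<1$. They enter and leave at the left end at rates $\alpha$ and $\gamma$, and
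they leave and enter at the right end at rates $\beta$ and $\delta$. The two
ends act as reservoirs of densities
\[
\rho_-=\frac1{1+a},\qquad \rho_+=\frac{b}{1+b},
\]
where $a,b\ge0$ are functions of the rates (Definition \ref{def:densities}).
The region $a>\max(b,1)$ is the \emph{low density phase}, $b>\max(a,1)$ is the
\emph{high density phase}, $a=b>1$ is the \emph{coexistence line}, and
$a,b\le 1$ is the \emph{maximal current phase}.

The steady state is well understood. Derrida \emph{et al.}\ \cite{DEHP} wrote it
as a matrix product, and Corteel and Williams \cite{CW1,CW3} wrote it as a sum
over tableaux. For $\gamma=\delta=0$ they explained their formula by a Markov
chain on permutation tableaux which projects to the PASEP \cite{CW2}, extending
work of Duchi and Schaeffer \cite{DS} on the case $q=0$ (the TASEP). Much less
has been proved about how the steady state is reached. The basic quantity is
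the \emph{spectral gap}
\[
\Gamma_N=\min\{-\operatorname{Re}z:\ z\neq0\text{ is an eigenvalue of the generator}\},
\]
which is the exponential rate of convergence. The chain is not reversible, so
the usual variational formula for the gap is not available.

The domain wall theory of \cite{KSKS,DuS} computes $\Gamma_N$ heuristically by
treating the shock between the densities $\rho_-$ and $\rho_+$ as a random
walker. In 2005 de Gier and Essler \cite{GE1,GE2} analyzed the Bethe equations
of the TASEP, relying on numerical work to select the relevant roots. They
recovered the domain wall answer in part of the low density phase, and found
that beyond the curve $b=a^{-1/3}$ the limiting gap no longer depends on $b$.
The steady state has no phase transition on this curve. They later treated
$q>0$ and found further crossovers \cite{GE3}. Proeme, Blythe and Evans
\cite{PBE} confirmed the TASEP transition numerically and left its mechanism
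open.

On the rigorous side, Gantert, Nestoridi and Schmid \cite{GNS} showed that the
mixing time has order $N$ in the low and high density phases. Elboim and Schmid
\cite{ES} proved cutoff there for the TASEP, and obtained the order $N^2$ on its
coexistence line. He and Schmid \cite{HS} found the limit profile when only one
end is open. On the curve $ab=1/q$ some eigenvalues are explicit, because a
shock then performs an exact random walk \cite{KJS}. To our knowledge the limit
of the gap with two open ends had not been established, even for the TASEP.

Our goal is to establish it. By symmetry we may assume $a\ge b$.

\begin{theorem}\label{main}
Let $0\le q<1$, $\alpha,\beta>0$ and $\gamma,\delta\ge0$, and suppose that
$a>\max(b,1)$. Put
\[
\lambda=\max\bigl(q,\ \sqrt{b/a},\ a^{-2/3}\bigr),\qquad c=\max\bigl(b,\sqrt\lambda\bigr),
\]
\[
\Gamma=(1-q)\Bigl(\frac1{1+a}-\frac1{1+\lambda a}+\frac1{1+c}-\frac{\lambda}{\lambda+c}\Bigr).
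\]
Then $\Gamma_N\ge\Gamma>0$ for every $N$, and $\Gamma_N\to\Gamma$ as $N\to\infty$.
\end{theorem}

Thus the low density phase splits into four regions, which meet at
$(a,b)=(q^{-3/2},q^{1/2})$:
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{l|l}
\text{region}&\Gamma/(1-q)\\ \hline
b\ge a^{-1/3},\ \ b\ge q^2a&\dfrac1{1+a}+\dfrac1{1+b}-\dfrac2{1+\sqrt{ab}}\\
b\le a^{-1/3},\ \ a\le q^{-3/2}&\dfrac{(a^{1/3}-1)^3}{1+a}\\
b\le\sqrt q,\ \ a\ge q^{-3/2}&\dfrac1{1+a}-\dfrac1{1+qa}+\dfrac{1-\sqrt q}{1+\sqrt q}\\
\sqrt q\le b\le q^2a&\dfrac1{1+a}-\dfrac1{1+qa}+\dfrac1{1+b}-\dfrac q{q+b}
\end{array}
\]
For $q=0$ only the first two occur, and they give the prediction of \cite{GE1}.
Our second result confirms the domain wall prediction on the coexistence line.

\begin{theorem}\label{coexistence}
Let the rates be as in Theorem \ref{main}, but with $a=b>1$. Then
\[
\lim_{N\to\infty}N^2\,\Gamma_N=\frac{(1-q)\,\pi^2}{a-a^{-1}}.
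\]
\end{theorem}

In the maximal current phase $\Gamma_N\to0$; see Remark \ref{maxcurrent}.

The proof also gives a mechanism for the transitions. The gap is the cost, per
unit time, of keeping a second class particle in the system. One can hold it in
a standing shock by raising the current on its left and lowering the current on
its right. When $b>\sqrt\lambda$ the current is lowered at the right boundary.
When $b<\sqrt\lambda$ it is lowered by an antishock in the bulk, whose cost does
not involve $b$. This is the transition of de Gier and Essler. One may also let
the two currents differ, at the price of a factor $q$ for each unit of
difference. This gives the constraint $\lambda\ge q$ and the last two regions.

As in \cite{CW2}, we study the PASEP through larger Markov chains, although ours
consist of several ordered copies of the process and not of tableaux. Several
ingredients come from earlier work. Locating a shock by labelled discrepancies
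goes back to Ferrari, Kipnis and Saada \cite{FKS}, and the blocking measures we
use to Liggett \cite{Li}. The geometric bound on labels and the coupling in
Proposition \ref{comparison} adapt the ``microscopic concavity'' of Bal\'azs and
Sepp\"al\"ainen \cite{BS}. Identity \eqref{eq:rains} is an open boundary form of
identities of Rains \cite{Ra}, Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS},
and Landon and Sosoe \cite{LS}. The role of antishocks in lowering the current
appears in Bodineau and Derrida \cite{BD}, and the Brownian motion of a shock on
$\mathbb Z$ is due to Ferrari and Fontes \cite{FF}.

The paper is organized as follows. Section \ref{sec:pasep} defines the PASEP and
relates its gap to second class particles. Section \ref{sec:labels} studies the
labels of discrepancies. Section \ref{sec:lower} proves that
$\Gamma_N\ge\Gamma$. Section \ref{sec:stationary} shows that certain
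perturbations of a stationary system do not travel upstream. Section
\ref{sec:upper} completes the proof of Theorem \ref{main}, and Section
\ref{sec:coex} proves Theorem \ref{coexistence}.

We do not obtain the finite size corrections predicted in \cite{GE1,GE3}, nor
the $N^{-3/2}$ asymptotics predicted in the maximal current phase
\cite{GE1,GP}. It is natural to ask whether couplings can reach these as well.

\section{The PASEP}\label{sec:pasep}

Throughout, $0\le q<1$, $\alpha,\beta>0$ and $\gamma,\delta\ge0$ are fixed, and
constants may depend on them. An event holds \emph{with high probability}
(w.h.p.) if it fails with probability $O(N^{-k})$ for every $k$. We use the
convention $0^0=1$.

\begin{definition}
The \emph{PASEP} is the continuous time Markov chain on $\{0,1\}^N$ with the
following transitions.
\begin{itemize}
\item At two neighboring sites, $10\to01$ at rate $1$ and $01\to10$ at rate $q$.
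\item At site $1$, $0\to1$ at rate $\alpha$ and $1\to0$ at rate $\gamma$.
\item At site $N$, $1\to0$ at rate $\beta$ and $0\to1$ at rate $\delta$.
\end{itemize}
\end{definition}

If $\mathcal L$ is the generator and $\gamma=\delta=0$, then the discrete time
chain of \cite{CW2} has transition matrix $I+\mathcal L/(N+1)$.

\begin{definition}\label{def:densities}
For $0<\rho<1$ put $j(\rho)=(1-q)\rho(1-\rho)$ and
\[
\alpha(\rho)=(1-q)\rho+\gamma\frac{\rho}{1-\rho},\qquad
\beta(\rho)=(1-q)(1-\rho)+\delta\frac{1-\rho}{\rho}.
\]
Define $\rho_-$ by $\alpha(\rho_-)=\alpha$, with $\rho_-=1$ if there is no
solution. Define $\rho_+$ by $\beta(\rho_+)=\beta$, with $\rho_+=0$ if there is
no solution. Put $a=(1-\rho_-)/\rho_-$ and $b=\rho_+/(1-\rho_+)$.

For $\rho,\sigma\in(0,1)$, the \emph{system $(\rho,\sigma)$} on an interval of
sites is the PASEP with $\alpha,\beta$ replaced by $\alpha(\rho),\beta(\sigma)$.
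\end{definition}

\begin{remark}
Reflecting the interval and exchanging particles with holes interchanges
$\alpha$ with $\beta$, $\gamma$ with $\delta$, and $a$ with $b$. We call the
image of a statement under this symmetry its \emph{mirror image}.
\end{remark}

\subsection{Clocks and currents}

Bond $x$ lies between sites $x$ and $x+1$, for $0\le x\le N$. Each bond carries
a \emph{forward} and a \emph{backward} Poisson clock. Their rates are $(1,q)$ in
the bulk, $(\alpha,\gamma)$ at bond $0$, and $(\beta,\delta)$ at bond $N$. When
a forward (backward) clock rings, a particle crosses the bond to the right
(left) if it can. We run all systems with the same clocks, and a system with a
larger boundary rate receives an extra independent clock. Each ring preserves
the sitewise order. Hence the system $(\rho,\sigma)$ stays below the system
$(\rho',\sigma')$ if it starts below it and $\rho\le\rho'$, $\sigma\le\sigma'$.

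A ring is \emph{idle} for a Markov chain built from the clocks if it does not
change the state. Given the trajectory of the chain, the idle rings are
independent Poisson processes, of the original rates, on the sets of times at
which a ring would be idle.

For a trajectory $\xi$, let $J_x(t)$ be the net number of particles that have
crossed bond $x$ to the right by time $t$. Then $|J_x(t)-J_y(t)|\le N$. Define
the \emph{height} $H_x(t)=J_x(t)+\sum_{y>x}\xi_0(y)$.

\begin{lemma}\label{heights}
Suppose that $\xi'$ is driven by a superset of the forward rings of $\xi$ and a
subset of its backward rings. Then $\max_x(H_x-H'_x)$ is nonincreasing in time.
In particular $J_N(t)$ is increasing in the forward rings and decreasing in the
backward rings, and a change of initial state changes it by at most $N$.
\end{lemma}

\begin{proof}
A forward ring at $x$ replaces $H_x$ by $\min(H_{x-1},H_{x+1}+1)$, and a
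backward ring replaces it by $\max(H_{x-1}-1,H_{x+1})$, where undefined terms
are omitted. These maps preserve order and commute with adding constants. The
first never lowers $H$ and the second never raises it.
\end{proof}

\subsection{Second class particles}

Let $S(t)$ be the probability that the trajectories started from the empty and
the full configuration differ at time $t$. Every other trajectory lies between
these two.

\begin{lemma}\label{gap}
We have $\lim_{t\to\infty}\frac1t\log S(t)=-\Gamma_N$, and
$S(t)\ge e^{-\Gamma_Nt}$ for all $t$.
\end{lemma}

\begin{proof}
Let $\Delta(t)$ be the largest total variation distance between two rows of
$e^{t\mathcal L}$. Then $\Delta(t)\le S(t)$. Also $S(t)$ is at most the expected
difference between the numbers of particles in the two extreme trajectories,
which is at most $N\Delta(t)$. The chain is irreducible, so the spectral radius
formula gives $\Delta(t)^{1/t}\to e^{-\Gamma_N}$. The last claim follows because
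$S$ is submultiplicative.
\end{proof}

Two trajectories which differ at exactly one site continue to do so until a
boundary clock acts on that site. We call the site a \emph{second class
particle}, and say that it is \emph{alive} until then. It is alive at time $t$
with probability at most $S(t)$. Let $Q^x$ be the second class particle given
by the initial states $1^{x-1}0^{N-x+1}$ and $1^x0^{N-x}$. Then
\begin{equation}\label{eq:chain}
S(t)=\PP(\text{one of }Q^1,\dots,Q^N\text{ is alive at time }t).
\end{equation}

\subsection{Time reversal}

In the \emph{reversed system} $(\rho,\sigma)$, particles jump left at rate $1$
and right at rate $q$. At the left end they leave at rate $\gamma+(1-q)(1-\rho)$
and enter at rate $\gamma\rho/(1-\rho)$. At the right end they enter at rate
$\delta+(1-q)\sigma$ and leave at rate $\delta(1-\sigma)/\sigma$. Let $\nu_x$ be
the product measure with density $\rho$ to the left of bond $x$ and density
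$\sigma$ to its right, and put
\[
g(\rho,\sigma)=\frac{\sigma(1-\rho)}{\rho(1-\sigma)}.
\]

\begin{lemma}\label{reversal}
Start the system $(\rho,\sigma)$ and the reversed system $(\rho,\sigma)$ from
$\nu_x$, and run them on $[0,t]$. The law of the second, read backwards in time,
has density
\[
g(\rho,\sigma)^{J_x(t)}\,e^{-(1-q)(\sigma-\rho)t}
\]
with respect to the law of the first. In particular
\begin{equation}\label{eq:rains}
\EE_{\nu_x}\,g(\rho,\sigma)^{J_x(t)}=e^{(1-q)(\sigma-\rho)t}.
\end{equation}
\end{lemma}

\begin{proof}
Put $u=\rho/(1-\rho)$ and $v=\sigma/(1-\sigma)$. The four boundary rates of the
reversed system are $\alpha(\rho)/u$, $\gamma u$, $\beta(\sigma)v$ and
$\delta/v$. We divide the weight of a reversed path by the weight of the path
$\xi$ itself. The jump rates contribute $u^{-J_0}v^{J_N}$. The initial states
contribute $\nu_x(\xi_t)/\nu_x(\xi_0)=u^{J_0-J_x}v^{J_x-J_N}$. In any state
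$\tau$, the total jump rate of the reversed system exceeds that of the original
by
\[
(1-q)\bigl[(\tau_N-\tau_1)+(\tau_1-\rho)+(\sigma-\tau_N)\bigr]=(1-q)(\sigma-\rho),
\]
where the three terms come from the bulk and the two ends. So the holding times
contribute $e^{-(1-q)(\sigma-\rho)t}$.
\end{proof}

When $\rho=\sigma$ the density is $1$. So the system $(\rho,\rho)$ started from
the product measure of density $\rho$ is stationary, and the reversed system is
its time reversal. We call it the \emph{stationary system of density $\rho$}.

\section{Discrepancies and their labels}\label{sec:labels}

Let $\eta\le\zeta$ be two trajectories on an interval which obey the same bulk
clocks and are part of a Markov chain built from the clocks. A
\emph{discrepancy} is a site at which they differ. Discrepancies keep their
order, and they appear and disappear only at the two ends. We label them by
consecutive integers, increasing from right to left, so that the rightmost one
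at time $0$ has label $1$. The labels present at time $t$ are then
$R_t+1,\dots,L_t$, where $R_t$ is the net number of discrepancies that have left
through the right end. We regard labels above $L_t$ as lying to the left of the
interval, and labels up to $R_t$ as lying to its right.

Whenever the labels $k$ and $k+1$ occupy neighboring sites, the rings of the
bond between them are idle. A \emph{red set} is a subset of $\mathbb Z$ which is
moved by these rings: a forward ring moves red from $k+1$ to $k$, and a backward
ring moves red from $k$ to $k+1$, provided that the target is not red. Away from
the ends, this is how a trajectory between $\eta$ and $\zeta$ evolves, if we
color red the discrepancies that it occupies.

Two cases will be important. If there is just one red label, we call it $y_t$.
It follows a second class particle added to $\eta$. It moves down at rate $1$
and up at rate $q$, whenever the target label is on a neighboring site. If there
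is just one label which is not red, we call it $z_t$. It follows a second class
particle removed from $\zeta$, and its two rates are those of $y$ interchanged.
Finally, let $\hat y$ be the chain with the same rates as $y$, run backwards in
time along the given trajectories. We write $\PPP$ for probability conditional
on the trajectory of the Markov chain.

\begin{lemma}\label{labels}
The following hold for any given trajectories.
\begin{enumerate}
\item If $q>0$, then for every set $G$ of paths on $[0,t]$,
\[
q^k\,\PPP(y\in G,\ y_t=m\mid y_0=k)=q^m\,\PPP(\hat y\in G,\ \hat y_0=k\mid \hat y_t=m).
\]
\item For integers $r\ge0$ we have $\PPP(y_t>r\mid y_0=1)\le q^r/(1-q)$.
\item Let $s\le t$, and start $\hat y$ from $\hat y_t=m$. Then for every $l$,
\[
\PPP(\hat y_s>l)\le\PPP(z_t<m\mid z_s=l)+\tfrac q{1-q}\,\PPP(\hat y_s=l).
\]
\item For each integer $m$ there is a red set $B^m$ which w.h.p., at all times up
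to $N^4$, contains every label $k\le m-\sqrt N$ and no label $k\ge m+\sqrt N$.
The probability bound is uniform in $m$ and in the trajectories.
\end{enumerate}
\end{lemma}

\begin{proof}
At every time the rates of $y$ are reversible for the measure $q^k$. This gives
(1), and hence $\PPP(y_t=m\mid y_0=1)\le q^{m-1}$, which gives (2). If $q=0$
then $y$ never increases and (2) is clear.

For (3), put $\theta=q/(1-q)$ and $D(k,l)=\mathbf 1_{l<k}-\theta\mathbf 1_{l=k}$.
Consider the moves between $i$ and $i+1$. The generator of $y$ acting on $k$ and
the generator of $z$ acting on $l$ both give zero on $D$ unless
$k,l\in\{i,i+1\}$. At $(k,l)=(i,i)$, $(i,i+1)$, $(i+1,i)$, $(i+1,i+1)$ they both
give $\theta$, $-q\theta$, $-1-\theta$, $\theta$. So if $\hat y$ and $z$ are
independent, the mean of $D(\hat y_r,z_r)$ does not depend on $r\in[s,t]$. Now
compare $r=s$ with $r=t$.

For (4), if $q=0$ take $B^m=\{k\le m\}$. Otherwise, at time $0$ color the labels
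red independently, label $k$ with odds $q^{k-m}$. This measure is reversible for
the moves between any two consecutive labels, so it is preserved in time. The
expected number of violations at time $0$, plus the expected number of jumps
which create one, is $O(N^4q^{\sqrt N})$.
\end{proof}

\section{The lower bound}\label{sec:lower}

In this section we prove the inequality $\Gamma_N\ge\Gamma$. We first bound the
lifetime of a second class particle by a difference of two currents.

\begin{proposition}\label{comparison}
Let $0\le\alpha\le\alpha'\le\alpha''$ and $\beta'\le\beta$. Let
$\xi\le\eta\le\zeta$ be the PASEPs with forward boundary rates $(\alpha,\beta)$,
$(\alpha',\beta')$ and $(\alpha'',\beta')$, started from the same state. A
second class particle added to $\xi$ at time $0$ is alive at time $t$ with
probability at most
\[
\frac1{1-q}\,\EE\,q^{R_t},\qquad\text{where }R_t=J^\zeta_N(t)-J^\eta_N(t)\ge0 .
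\]
\end{proposition}

\begin{proof}
Label the discrepancies of $\eta\le\zeta$. There are none at time $0$, and none
is created at the right end. Start $y$ from $y_0=1$. Let $Y$ be the position of
the label $y$, with $Y=0$ if $y>L$ and $Y=N+1$ if $y\le R$. We will construct
the second class particle $Q$ so that $Y\le Q$ while $Q$ is alive. Survival then
implies $y_t>R_t$, and Lemma \ref{labels}(2) finishes the proof.

The particle $Q$ sits on a hole of $\xi$. It is displaced when a particle of
$\xi$ jumps onto it. It also makes \emph{free moves} to a neighboring hole of
$\xi$, at rate $1$ to the right and $q$ to the left. Free moves do not change
$\xi$, and we may generate them in any adapted way with these rates. In the
bulk, $Y$ moves by the same rules relative to $\eta$.

While $Y<Q$, we generate the free moves with new independent clocks. The two
cannot exchange places: if $1\le Y=Q-1$ then $\xi(Y)=0$, so a move of $Q$ to the
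left is free. Now let $Y=Q$, and consider a neighboring site $x$.
\begin{itemize}
\item If $\xi(x)=\eta(x)=1$, the same ring moves both to $x$.
\item If $\xi(x)=\eta(x)=0$, the rates agree, and we move $Q$ to $x$ when $Y$
moves there.
\item If $\xi(x)<\eta(x)$ and $x=Q+1$, then $Y$ moves to $x$ at rate $q$. We move
$Q$ along with it, and also alone at rate $1-q$.
\item If $\xi(x)<\eta(x)$ and $x=Q-1$, then $Y$ moves to $x$ at rate $1$. We move
$Q$ along with it with probability $q$.
\end{itemize}
This gives $(\xi,Q)$ the correct rates and preserves $Y\le Q$. At the left end
$Y$ only moves between $0$ and $1$, which also preserves it. Finally, if $Y$
leaves through the right end then $Q=N$, and the same ring kills $Q$, because
$\beta'\le\beta$.
\end{proof}

Now assume $a>\max(b,1)$, and let $\lambda\in(0,1)$ and $c$ be as in Theorem
\ref{main}. Define three densities
\[
\rho_1=\frac1{1+\lambda a},\qquad\rho_2=\frac c{c+\lambda},\qquad\rho_3=\frac c{1+c}.
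\]
They satisfy
\begin{equation}\label{eq:odds}
g(\rho_-,\rho_1)=\lambda^{-1},\qquad g(\rho_2,\rho_3)=\lambda,\qquad
\Gamma=(1-q)(\rho_--\rho_1+\rho_2-\rho_3).
\end{equation}
The definition of $\lambda$ gives $\lambda^2a\ge c$, with equality unless
$\lambda=q$. Hence
\begin{equation}\label{eq:order}
\rho_-<\rho_1\le1-\rho_2\le\rho_3<\rho_2,\qquad\rho_+\le\rho_3,
\end{equation}
and we have the two alternatives
\begin{equation}\label{eq:alt}
\rho_1=1-\rho_2\ \text{ or }\ \lambda=q;\qquad\qquad
\rho_3=\rho_+\ \text{ or }\ \rho_3=1-\rho_2 .
\end{equation}
By \eqref{eq:odds}, the intervals $[\rho_-,\rho_1]$ and $[\rho_3,\rho_2]$ have the
same measure under $d\rho/j(\rho)$. By \eqref{eq:order}, $j$ is larger inside
the second. So the second is longer, and $\Gamma>0$.

\begin{proposition}\label{lower}
If $a>\max(b,1)$, then for all $N$ and $t$,
\[
S(t)\le\frac N{1-q}\,\lambda^{-2N}e^{-\Gamma t},
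\]
and hence $\Gamma_N\ge\Gamma$. The same bound on $S(t)$, with the same $\lambda$
and $\Gamma$, holds if $\alpha$ is replaced by any smaller nonnegative rate.
\end{proposition}

\begin{proof}
Apply Proposition \ref{comparison} with $\eta$ the system $(\rho_-,\rho_3)$ and
$\zeta$ the system $(\rho_2,\rho_3)$. The Harris inequality for Poisson
processes \cite[Theorem 20.4]{LP} says that two square integrable functions are
nonnegatively correlated if both increase in one family of clocks and decrease
in the rest. Since $q\le\lambda<1$ and $R_t\ge0$, this and Lemma \ref{heights}
give
\[
\EE\,q^{R_t}\le\EE\,\lambda^{J^\zeta_N(t)-J^\eta_N(t)}
\le\EE\,\lambda^{J^\zeta_N(t)}\cdot\EE\,\lambda^{-J^\eta_N(t)}.
\]
By \eqref{eq:rains} and Lemma \ref{heights}, the first factor is at most
$\lambda^{-N}e^{(1-q)(\rho_3-\rho_2)t}$. Since $\rho_1\le\rho_3$, the current of
$\eta$ is at most that of the system $(\rho_-,\rho_1)$. So the second factor is
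at most $\lambda^{-N}e^{(1-q)(\rho_1-\rho_-)t}$. Now use \eqref{eq:odds},
\eqref{eq:chain} and Lemma \ref{gap}.
\end{proof}

A consequence is that, in every phase, the gap is already determined at times
slightly larger than $N$.

\begin{lemma}\label{finite-time}
For any values of the rates there is a constant $C$ such that
$S(t)\le e^{CN-\Gamma_Nt}$ for all $N$ and $t$.
\end{lemma}

\begin{proof}
We claim that from any state with a second class particle, and for any $x$, the
initial state of $Q^x$ is reached with probability at least $e^{-C'N}$. We reach
it in time $O(N)$, during which we require the two backward boundary clocks to
be silent.

First \emph{freeze} the second class particle for time $C_1N$, by requiring that
no clock next to it rings. The sites to its right then form a PASEP with
$\alpha=\gamma=\delta=0$. By the last sentence of Proposition \ref{lower}, they
are empty at the end with probability at least $1/2$, if $C_1$ is large. By the
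mirror image, the sites to its left are independently full with probability at
least $1/2$. Next move the particle to $x$, through the full or the empty block.
Each step requires one forward ring in a unit of time during which the other
nearby clocks are silent. Finally freeze it again. Each stage has probability
at least $e^{-O(N)}$, which proves the claim.

If the extreme trajectories differ at time $t_1$, then two states differing at
one site lie between them. The claim and \eqref{eq:chain} now give
$S(t_1+t_2)\ge S(t_1)\,e^{-C'N}S(t_2)/N$. So $e^{-CN}S$ is supermultiplicative
for a suitable $C$, and the result follows from Lemma \ref{gap}.
\end{proof}

\section{Perturbations of stationary systems}\label{sec:stationary}

We need two facts about stationary systems. The first is a concentration bound.

\begin{lemma}\label{concentration}
Consider the stationary system of a fixed density $\rho$ on at most $N$ sites.
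\begin{enumerate}
\item For $|\mu|\le1$ we have $\EE\,e^{\mu(J_x(t)-j(\rho)t)}\le e^{C\mu^2(N+t)}$.
\item W.h.p., for all bonds $x$ and all $0\le s\le t\le N^3$,
\[
|J_x(t)-J_x(s)-j(\rho)(t-s)|\le N^{0.1}\sqrt{N+t-s},
\]
and at time $t$ the number of particles in every subinterval is within $N^{0.6}$
of its mean.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\sigma$ with $g(\rho,\sigma)=e^{2\mu}$. Let $\PP'$ be the law of the
initial state and the clocks for the system $(\rho,\sigma)$ started from
$\nu_x$. It differs from the stationary law $\PP$ by changes of size $O(\mu)$ in
one Poisson rate and at most $N$ Bernoulli parameters. Hence
\begin{equation}\label{eq:density}
\EE'(d\PP/d\PP')^2,\quad\EE(d\PP'/d\PP)^2\ \le\ e^{C\mu^2(N+t)}.
\end{equation}
By \eqref{eq:rains}, $\EE'e^{2\mu J_x(t)}=e^{2\mu j(\rho)t+O(\mu^2t)}$. The
Cauchy--Schwarz inequality gives (1). At integer times, (2) follows from (1),
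Hoeffding's inequality and a union bound, with room to spare. It extends to all
times because w.h.p.\ no clock rings $\sqrt N$ times in a unit of time.
\end{proof}

Given a trajectory $\eta$, a site $n$ and a function $f$ of time with values in
$\{0,1\}$, let $\eta^f$ be the trajectory on the sites left of $n$ which has the
initial state and the clocks of $\eta$, but sees the value $f$ at site $n$. We
say that site $n$ is \emph{forced} to be $f$. In the next lemma $f$ may depend
on the clocks in any way.

\begin{lemma}\label{locality}
Fix $\epsilon>0$ and $0<\rho<\sigma\le1-\rho$. Let $\eta\le\zeta$ be stationary
systems of densities $\rho$ and $\sigma$ on at most $N$ sites, and let $n$ be
one of the sites. Consider times up to $N^{3/2}$, or up to $N^3$ if
$\sigma<1-\rho$. Then w.h.p., for every $f$ with $f\le\zeta(n)$ at all times, we
have $\eta^f=\eta$ at all sites $x\le n-\epsilon N$.
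\end{lemma}

\begin{proof}
Let $\xi^-$ and $\xi^+$ be $\eta^f$ for $f=0$ and $f=\zeta(n)$. Then $\eta$ and
every admissible $\eta^f$ lie between $\xi^-$ and $\xi^+$, and $\xi^+\le\zeta$.
Label the discrepancies of $\xi^-\le\zeta$ to the left of $n$, and color red
those occupied by $\xi^+$. Initially none is red. We must show that no red
discrepancy reaches $x=\lfloor n-\epsilon N\rfloor$.

Red is created only at the label $R_s+1$. So on the event in Lemma
\ref{labels}(4), the red labels are contained in $B^m$ for as long as
$R_s+1\le m-\sqrt N$. A union bound over $0\le m\le N^4$ shows that w.h.p., at
every time $s$, all red labels are at most
\begin{equation}\label{eq:red}
\max_{r\le s}R_r+3\sqrt N.
\end{equation}

Put $A_s=J^\zeta_{n-1}(s)-J^\eta_{n-1}(s)$. Until red first reaches $x$, the
trajectories $\xi^-$ and $\eta$ have the same current across bond $x$.
Conservation of particles then gives
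\begin{equation}\label{eq:count}
R_s+\sum_{x<i<n}(\zeta_s-\xi^-_s)(i)=A_s+\sum_{x<i<n}(\zeta_s-\eta_s)(i).
\end{equation}
In particular $R_s\le A_s$. Since $j(\sigma)\ge j(\rho)$, with strict inequality
if $\sigma<1-\rho$, Lemma \ref{concentration} gives
$\max_{r\le s}A_r\le A_s+O(N^{0.85})$ in both ranges of time. So \eqref{eq:red}
is at most $A_s+o(N)$. But a discrepancy at site $x+1$ has the label
\eqref{eq:count}, which is $A_s+(\sigma-\rho)\epsilon N+o(N)$. It is therefore
never red.
\end{proof}

\begin{remark}\label{variants}
We also refer to the following variants as Lemma \ref{locality}.
\begin{itemize}
\item If $\rho<1/2$, we can always adjoin a system $\zeta$ of density $1/2$. So
the conclusion holds for every $f\le\eta(n)$.
\item The mirror image concerns densities $1-\sigma\le\rho<\sigma$. It says that
forcing site $n$ of $\zeta$ to be some $f\ge\eta(n)$ has no effect at the sites
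$x\ge n+\epsilon N$.
\item The lemma applies to reversed systems after reflecting the interval, and
also after exchanging particles with holes. Indeed their entry rates increase
and their exit rates decrease with the density, and they satisfy Lemma
\ref{concentration}(2) by time reversal. The proof used nothing else about the
boundaries.
\end{itemize}
\end{remark}

\section{The upper bound}\label{sec:upper}

We now finish the proof of Theorem \ref{main}. Put $t=N^{3/2}$. By Lemma
\ref{finite-time}, it suffices to show that
\begin{equation}\label{eq:goal}
S(t)\ge e^{-\Gamma t-o(t)}.
\end{equation}
We will tilt the law of the clocks so that the two ends act on the bulk like
reservoirs of densities $\rho_1$ and $\rho_2$.

Put $\ell=\lfloor N/20\rfloor$ and $\kappa=j(\rho_2)-j(\rho_1)\ge0$. We use Lemma
\ref{locality} with $\epsilon=1/40$, and all trajectories are taken on the time
interval $[0,t]$. We often \emph{paste} trajectories: if two trajectories on
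overlapping intervals agree at two neighboring sites, then we may follow the
first to the left of these sites and the second to their right. The result obeys
the rings of the first on the left and those of the second on the right.

\subsection{The tilted clocks}

\begin{proposition}\label{tilt}
On one probability space we can construct stationary systems $\eta\le\zeta$ on
$[1,N]$ of densities $\rho_1$ and $\rho_2$, a random family $\omega$ of rings for
the PASEP, and trajectories $\tilde\eta$ on $[1,10\ell]$ and $\tilde\zeta$ on
$[10\ell+1,N]$ which obey $\omega$ except at bond $10\ell$, with the following
properties.
\begin{enumerate}
\item W.h.p., $\omega$ agrees with the clocks of $\eta$ and $\zeta$ inside
$[\ell,16\ell]$, and $\tilde\eta=\eta$ on $[\ell,9\ell]$, and
$\tilde\zeta=\zeta$ on $[11\ell,16\ell]$.
\item Let $F\ge0$ be a function of the rings such that $F(\omega)\ge F_0$ with
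probability at least $1/2$. Then for the Poisson clocks of the PASEP,
\[
\EE F\ge F_0\,\lambda^{-\kappa t}e^{-\Gamma t-o(t)}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Run the system $(\rho_-,\rho_1)$ on $[1,10\ell]$ from $\nu_0$. Independently run
the system $(\rho_2,\rho_3)$ on $[10\ell+1,N]$ from $\nu_{17\ell}$. Tilt the
joint law of their initial states and clocks by
\[
M=\lambda^{J_{17\ell}(t)-J_0(t)}\,e^{\Gamma t},
\]
where $J_0$ refers to the first system and $J_{17\ell}$ to the second. By Lemma
\ref{reversal} and \eqref{eq:odds}, $M$ has mean $1$. Moreover the tilted
trajectories $\tilde\eta$ and $\zeta^*$, read backwards in time, are independent
reversed systems. We couple each of them with stationary reversed systems, and
apply Lemma \ref{locality} three times.

\begin{itemize}
\item The reversed system $(\rho_-,\rho_1)$ lies below the stationary one of
density $\rho_1<1/2$, and is perturbed only at site $1$. Its particles drift to
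the left. So w.h.p.\ $\tilde\eta$ agrees on $[\ell,10\ell]$ with a stationary
system $\eta^\circ$ on $[1,10\ell]$ of density $\rho_1$.
\item The reversed system $(\rho_2,\rho_3)$ lies between the stationary ones of
densities $\rho_3$ and $\rho_2$. Its holes drift to the right, and the two hole
densities satisfy $1-\rho_2<1-\rho_3\le\rho_2$. So w.h.p.\ $\zeta^*$ agrees on
$[10\ell+1,16\ell]$ with a stationary system $\zeta^\circ$ on $[10\ell+1,N]$ of
density $\rho_2$.
\item If $\rho_3\ne\rho_+$, then $\rho_3=1-\rho_2$ by \eqref{eq:alt}, and we can
apply the lemma to the particles of the same reversed system. So w.h.p.\
$\zeta^*$ also agrees on $[18\ell,N]$ with a stationary system of density
$\rho_3<1/2$.
\end{itemize}

We now read time forwards again. Since $M$ depends only on the trajectories, the
idle rings are conditionally Poisson after tilting as well. We obtain the clocks
of each of the above trajectories by adding idle rings from one independent
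family of Poisson processes. Then the clocks agree wherever the trajectories do.

Let $\omega$ consist of the clocks of $\tilde\eta$ and $\zeta^*$, with new bulk
clocks at bond $10\ell$, and a new extra forward clock of rate
$\beta-\beta(\rho_3)$ at bond $N$. Without the tilt, $\omega$ would have the law
of the clocks of the PASEP. By the agreement with $\eta^\circ$ and $\zeta^\circ$
and Lemma \ref{concentration}, w.h.p.\
$M=\lambda^{\kappa t}e^{\Gamma t+o(t)}$. This proves (2).

Let $\tilde\zeta$ be obtained from $\zeta^*$ by letting the extra clock act. If
$\rho_3=\rho_+$ this clock has rate $0$. Otherwise it can only remove particles
at site $N$. Lemma \ref{locality} for the stationary system of density $\rho_3$,
followed by pasting, shows that w.h.p.\ $\tilde\zeta=\zeta^*$ at all sites up to
$19\ell$.

Finally we define $\eta\le\zeta$. Their bulk clocks are those of $\eta^\circ$ and
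$\zeta^\circ$, together with the new clocks at bond $10\ell$. The system $\eta$
has the left boundary clocks of $\eta^\circ$, and its initial state extends that
of $\eta^\circ$. The system $\zeta$ is related in the same way to $\zeta^\circ$
at the right end. The remaining data are sampled with new randomness. By Lemma
\ref{locality}, w.h.p.\ both $\eta$ and $\eta^\circ$ agree on $[1,9\ell]$ with
the trajectory in which site $10\ell$ is forced to be $0$. By the mirror image,
$\zeta=\zeta^\circ$ on $[11\ell,N]$. This proves (1).
\end{proof}

By \eqref{eq:alt}, there are two cases to consider.

\subsection{Case 1: $\rho_1+\rho_2=1$}

Here $\kappa=0$. Using the clocks of $\eta$ and $\zeta$, run the system
$(\rho_1,\rho_2)$ from two initial states. Each equals $\eta_0$ up to a site $x$
and $\zeta_0$ after it, where $x=9\ell$ for the first and $x=11\ell$ for the
second. W.h.p.\ these states have different numbers of particles.

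Both trajectories lie between $\eta$ and $\zeta$. By Lemma \ref{locality} and
its mirror image, w.h.p.\ both agree with $\eta$ on $[1,8\ell]$ and with $\zeta$
on $[12\ell,N]$. Paste $\tilde\eta$ and $\tilde\zeta$ onto each of them. We get
two trajectories of the PASEP driven by $\omega$. They always agree near both
ends, so they still have different numbers of particles at time $t$. Now apply
Proposition \ref{tilt}(2), with $F$ the indicator that the extreme trajectories
differ at time $t$. This gives \eqref{eq:goal}.

\subsection{Case 2: $\rho_1+\rho_2<1$ and $\lambda=q>0$}

Here discrepancies flow through the system at rate $\kappa>0$. We show that a
second class particle can let them pass at the cost of a factor $q$ each.

Given rings for the PASEP, let $\xi$ be a trajectory of the PASEP. Let $\xi'$ be
a trajectory on $[2\ell+1,N]$ in which site $2\ell$ is forced to be $1$, with
$\xi\le\xi'$ at time $0$ and hence always. Label their discrepancies, and call a
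path of labels on $[0,t]$ \emph{good} if its position always lies in
$(3\ell,N]$. Define
\[
F=\max_{\xi_0\le\xi'_0}\ \sum_{k\ge1}\PPP(y\text{ is good}\mid y_0=k).
\]
If $y$ is good, then the second class particle that it follows is alive at time
$t$. There are at most $4^N$ initial pairs and at most $N$ labels present at
time $0$. So for the Poisson clocks,
\begin{equation}\label{eq:F}
\EE F\le4^NN\,S(t).
\end{equation}
We now bound $F(\omega)$ from below, in three steps.

\subsubsection{The choice of $\xi$ and $\xi'$}
Force site $2\ell$ of $\zeta$ to be $1$. Since $\rho_2>1/2$, w.h.p.\ this has no
effect on $[3\ell,N]$. Pasting on $\tilde\zeta$ gives a trajectory $\xi'$ driven
by $\omega$, which equals $\zeta$ on $[3\ell,16\ell]$.

Let $\xi$ be driven by $\omega$, with initial state $\tilde\eta_0$ on $[1,\ell]$,
$\eta_0$ on $[\ell,10\ell]$, and $0$ elsewhere. Then
$\xi(10\ell)\le\xi'(10\ell)=\zeta(10\ell)$ at all times. So by Lemma
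\ref{locality}, forcing site $10\ell$ of $\eta$ to be $\xi(10\ell)$ has no
effect on $[1,9\ell]$. Pasting $\tilde\eta$ onto this forced trajectory gives a
trajectory with the same initial state, rings and values at site $10\ell$ as
$\xi$, which therefore equals $\xi$. Thus w.h.p.
\begin{equation}\label{eq:zone}
(\xi,\xi')=(\eta,\zeta)\quad\text{on }[3\ell,9\ell].
\end{equation}

\subsubsection{The chain $z$ does not cross to the right}
We first record a standard bound on speeds. For Poisson clocks of total rate at
most $4$ per bond, w.h.p.\ there is no time interval of length $\ell/10$ in
$[0,t]$ during which $\ell$ consecutive bonds ring in order.

Fix an integer time $s$ and a site $x\in[6\ell,7\ell]$. Consider the second
class particle obtained by setting $\zeta_s(x)$ equal to $0$ and to $1$. Its
motion is independent of $\zeta_s(x)$, so we may condition on $\zeta_s(x)=0$, an
event of probability $1-\rho_2$. The upper trajectory then lies above $\zeta$.
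By the mirror image of Lemma \ref{locality}, w.h.p.\ the particle does not reach
$8\ell$. We take a union bound over $s$ and $x$ and use the bound on speeds. It
follows that w.h.p.\ no chain $z$ of the pair $(\eta,\zeta)$, started at any
time, travels from $6\ell$ to $8\ell$.

The conditional probability that some chain $z$ makes such a crossing depends
only on the trajectories in $[6\ell,8\ell]$. By Markov's inequality and
\eqref{eq:zone}, w.h.p.\ it is at most $1/N$ for the pair $(\xi,\xi')$ too.

\subsubsection{Reversing the chain $y$}
Let $m$ be the label of a discrepancy of $(\xi,\xi')$ in $[8\ell,9\ell]$ at time
$t$. By \eqref{eq:zone} and Lemma \ref{concentration}, w.h.p.\ there is one, and
$m=\kappa t+o(t)$. Moreover $[5\ell,6\ell]$ always contains at least
$(\rho_2-\rho_1)\ell/2$ discrepancies.

Start $\hat y$ from $\hat y_t=m$. Fix $s\le t$, and average Lemma
\ref{labels}(3) over the labels $l$ which lie in $[5\ell,6\ell]$ at time $s$.
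For such $l$ the event $z_t<m$ requires a crossing from $6\ell$ to $8\ell$. Hence
\[
\PPP(\hat y_s\text{ lies to the left of }5\ell)=O(1/N).
\]
We apply this at $O(N^{1/2})$ times, spaced at most $\ell/10$ apart. Inside
$[3\ell,5\ell]$ the position of $\hat y$ changes only at rings of the clocks of
$\eta$, or of its own independent clocks. So between these times we may use the
bound on speeds. No discrepancy is created at the right end, so $\hat y$ cannot
leave there as time runs backwards. We conclude that w.h.p.\
$\PPP(\hat y\text{ is good})\ge1/2$.

By Lemma \ref{labels}(1), w.h.p.\ $F(\omega)\ge q^m/2=q^{\kappa t}e^{-o(t)}$.
Since $\lambda=q$, Proposition \ref{tilt}(2) gives $\EE F\ge e^{-\Gamma t-o(t)}$.
With \eqref{eq:F} this proves \eqref{eq:goal}, and Theorem \ref{main} follows.
\qed

\begin{remark}\label{maxcurrent}
The same argument shows that $\Gamma_N\to0$ if $a,b\le1$. For small $h>0$ take
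$\rho_1=\frac12-h$, $\rho_2=\frac12+h$ and $\rho_3=\max(\rho_+,\rho_1)$. Our
treatment of the right half in Proposition \ref{tilt} used only the relations
among $\rho_+,\rho_2,\rho_3$ in \eqref{eq:order} and \eqref{eq:alt}, which still
hold. Tilt that half by the density in Lemma \ref{reversal}, and treat the left
half by the mirror image. Then w.h.p.\ $M=e^{O(ht)}$, so Case 1 gives
$\limsup\Gamma_N=O(h)$.
\end{remark}

\section{The coexistence line}\label{sec:coex}

In this section we prove Theorem \ref{coexistence}. Put $\rho=\rho_-<1/2$, so
that the PASEP is the system $(\rho,1-\rho)$. Put $w=1-2\rho$ and $v=j(\rho)w$.
The limit in the theorem equals $\pi^2v/w^2$.

Let $\eta\le\zeta$ be the stationary systems of densities $\rho$ and $1-\rho$,
with initial values independent from site to site. Label their discrepancies, so
that $R=H^\zeta_N-H^\eta_N$ and $L=H^\zeta_0-H^\eta_0$. By Lemma
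\ref{concentration}, w.h.p.\ $L-R=wN+O(N^{0.6})$ up to time $N^3$. The systems
$(\rho,\rho)$ and $(1-\rho,1-\rho)$ are in the low and the high density phase.
So by Proposition \ref{lower} and its mirror image,
\begin{equation}\label{eq:mix}
\text{for each of them, w.h.p.\ all trajectories merge within time }N^{3/2}.
\end{equation}

\subsection{The motion of the labels}

\begin{lemma}\label{brownian}
The process $s\mapsto R_{sN^2}/N$ converges in law, uniformly on compact
intervals, to a Brownian motion $W$ with variance $2v$ per unit time.
\end{lemma}

\begin{proof}
Put $X_N(s)=(J_0^\eta(sN^2)-j(\rho)sN^2)/N$. Lemma \ref{concentration}(1) gives
$\EE|X_N(s)-X_N(s')|^4\le C(s-s')^2$ when $|s-s'|\ge1/N$, and part (2) controls
shorter intervals. So $X_N$ is tight, with continuous centered limits. The
increments of a limit $X$ are stationary. They are also independent, by
\eqref{eq:mix} and because $X_N$ changes by $o(1)$ while $\eta$ runs for time
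$N^{3/2}$. So $X$ is a Brownian motion.

To find its variance, choose $\sigma$ with $g(\rho,\sigma)=e^{1/N}$. Define
$X'_N$ by the same formula as $X_N$, for the system $(\rho,\sigma)$ started from
$\nu_0$. By \eqref{eq:rains},
\[
\EE\,e^{X'_N(1)}=\exp\bigl((1-q)(\sigma-\rho)N^2-j(\rho)N\bigr)\longrightarrow e^{v/2}.
\]
The measure $\nu_0$ is within $o(1)$ in total variation of the law of $\eta_0$.
Started from $\eta_0$, the system $(\rho,\sigma)$ lies below a stationary system
of density $1/2$. So by Lemma \ref{locality} with $n=N$, the variable $X'_N(1)$
has the same limit law as $X_N(1)$. Moreover $\EE\,e^{2X_N'(1)}$ is bounded, by
\eqref{eq:density}, Lemma \ref{concentration}(1) and the Cauchy--Schwarz
inequality. Hence $\EE\,e^{X(1)}=e^{v/2}$, and $X$ has variance $v$.

The mirror image gives the same limit for $J^\zeta_N$. By Lemma \ref{locality},
w.h.p.\ $J_0^\eta$ is unchanged if the middle site is forced to be $0$, and
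$J^\zeta_N$ is unchanged if it is forced to be $1$. The two forced currents
depend on disjoint sets of sites and clocks, so the two limits are independent.
Finally $R=J^\zeta_N-J^\eta_0+O(N^{0.6})$ w.h.p., and $j(\rho)=j(1-\rho)$.
\end{proof}

We will use the fact that the principal Dirichlet eigenvalue of $W$ on an
interval of length $d$ is $\pi^2v/d^2$. Fix a small $\epsilon>0$ and $T\ge1$.

\subsection{The lower bound on the gap}

Fix $x$. Let $\xi$ be the PASEP started from $1^{x-1}0^{N-x+1}$, with height $H$.
Let $\xi^+$ be the system $(1-\rho,1-\rho)$ started from $1^x0^{N-x}$, with
height $H^+$. Then $H_N^+-H_N$ is nondecreasing, and counts the discrepancies of
$\xi\le\xi^+$ that have left through the right end. While $Q^x$ is alive, it
follows the chain $y$ of this pair started from $1$. By Lemma \ref{labels}(2),
w.h.p.\ $Q^x$ is dead at time $TN^2$ if $H_N^+-H_N$ has reached $\epsilon N$ by
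then.

By \eqref{eq:mix}, w.h.p.\ $H^+=H^\zeta+K$ from time $N^{3/2}$ on, for a random
constant $K$. By Lemma \ref{heights}, $H\le H^+$ and $\max_i(H_i-H_i^\eta)$ is
nonincreasing. So for $N^{3/2}\le s\le s'$,
\[
H_N(s')-H_N^\eta(s')\le\max_i\bigl(H^+_i(s)-H_i^\eta(s)\bigr)=L_s+K,
\]
which gives $H^+_N(s')-H_N(s')\ge R_{s'}-L_s$. The mirror image of this argument
involves $R_s-L_{s'}$ in place of $R_{s'}-L_s$. Therefore w.h.p.\ all of
$Q^1,\dots,Q^N$ are dead at time $TN^2$, unless the oscillation of $R$ on
$[N^{3/2},TN^2]$ is at most $(w+2\epsilon)N$. By \eqref{eq:chain} and Lemma
\ref{brownian},
\[
\limsup_{N\to\infty}S(TN^2)
\le\PP\Bigl(\max_{[0,T]}W-\min_{[0,T]}W\le w+2\epsilon\Bigr)
\le C_\epsilon\,e^{-\pi^2vT/(w+3\epsilon)^2}.
\]
For the last inequality, note that such a path stays in one of $O(1/\epsilon)$
fixed intervals of length $w+3\epsilon$. We apply Lemma \ref{gap}, and then let
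$T\to\infty$ and $\epsilon\to0$. This gives $\liminf N^2\Gamma_N\ge\pi^2v/w^2$.

\subsection{The upper bound on the gap}

Let $m=\lfloor wN/2\rfloor$, and let $\mathcal E$ be the event that
$R_s\le m-\epsilon N$ and $L_s\ge m+\epsilon N$ for all $s\le N^4$. Condition on
trajectories in $\mathcal E$, and consider the red sets $B^m$ and $B^{m'}$ of
Lemma \ref{labels}(4), where $m'=m+\lceil3\sqrt N\rceil$. W.h.p., for each of
them, every discrepancy created at the right end is red and no discrepancy
created at the left end is red. Adding the red discrepancies to $\eta$ then gives
a trajectory which obeys the boundary clocks of $\eta$ on the left and those of
$\zeta$ on the right. This is a trajectory of the PASEP. The two trajectories
obtained in this way always differ at the label $m+\lceil\sqrt N\rceil$. Hence
$S(N^4)\ge\frac12\PP(\mathcal E)$ for large $N$.

To estimate $\PP(\mathcal E)$, call a state of the pair $(\eta,\zeta)$
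\emph{typical} if $|L-R-wN|\le N^{0.9}$ and if, starting from it, $R$ and $L$
change by at most $N^{0.9}$ within time $N^{3/2}$ with probability at least
$1-1/N$. By Lemma \ref{concentration} and Markov's inequality, a pair of
stationary systems is w.h.p.\ typical at any given time. By \eqref{eq:mix}, a
pair started from any state merges with a pair of stationary systems within time
$N^{3/2}$. So the following hold uniformly over typical starting states: the
rescaled increments of $R$ converge to $W$; and with probability tending to $1$,
$L-R\ge(w-\epsilon)N$ up to time $TN^2$ and the state at that time is typical.

Now divide time into blocks of length $TN^2$. Call a block \emph{successful} if
$|R|\le(w/2-2\epsilon)N$ and $L-R\ge(w-\epsilon)N$ throughout it, and if it ends
in a typical state with $|R|\le\epsilon N$. Suppose that a block begins in a
typical state with $|R|\le\epsilon N$. Then for large $N$ it is successful with
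probability at least $c_\epsilon e^{-\pi^2vT/(w-4\epsilon)^2}$, where
$c_\epsilon>0$ does not depend on $T$. If the first $\lceil N^2/T\rceil$ blocks
are successful, then $\mathcal E$ holds. By the Markov property and Lemma
\ref{finite-time},
\[
\Gamma_NN^4\le O(N)+\Bigl\lceil\frac{N^2}T\Bigr\rceil
\Bigl(\frac{\pi^2vT}{(w-4\epsilon)^2}-\log c_\epsilon\Bigr).
\]
Dividing by $N^2$, and letting $N\to\infty$, $T\to\infty$ and $\epsilon\to0$ in
this order, we get $\limsup N^2\Gamma_N\le\pi^2v/w^2$. This proves Theorem
\ref{coexistence}. \qed

\end{document}
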